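\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\negl}{O(w^{-\infty})}
\newcommand{\nF}{\mathsf{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Invertible states have a well-defined chiral central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the chiral central charge of every invertible state of a two-dimensional lattice system of spins or fermions, as the limit of an equilibrium energy current along an edge. It is real, additive, and invariant under all automorphisms which preserve locality up to rapidly decaying tails. For free fermions it is half the Chern number. As an application we prove, for invertible states, Kitaev's prediction that a non-zero chiral central charge excludes commuting parent Hamiltonians, including those of infinite range.
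\end{abstract}

\maketitle

\section{Introduction}

At a low temperature $T$, the edge of a gapped two-dimensional system is expected to carry an energy current $\frac{\pi}{12}cT^2$, where the \textit{chiral central charge} $c$ depends only on the phase of the bulk \cite{KaFi,K}. Unlike the Hall conductance, $c$ requires no symmetry. Kitaev raised the problem of defining it for lattice systems in Appendix D of \cite{K}. He argued that it is half the Chern number for free fermions, and that it vanishes if the terms of the Hamiltonian commute. The second statement is recorded as a conjecture in \cite{JST}, where it is also shown to fail for infinite-dimensional sites.

\medskip

Several partial solutions are known. Kapustin and Spodyneiko \cite{KS1,KS2} obtain a relative invariant from assumptions on the correlations of Gibbs states. The modular commutator \cite{KSKA} needs only the ground state, but it is not constant on phases \cite{GL}. The closest rigorous results are due to Sopenko, who uses permutations of several copies of an invertible state to define indices with values in $U(1)$. The index of \cite{S1} detects the Chern number modulo $48$, and its refinement \cite{S2} is conjectured to encode $c$. For commuting Hamiltonians with a conserved charge, the electric Hall conductance is known to vanish \cite{KF,ZLB}.

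\medskip

In this paper we solve the problem for all invertible states. We prove that the edge current has the predicted asymptotics, with a coefficient $c$ which depends only on the state and is an additive invariant of its phase (Theorem \ref{thm:main}). No symmetry, translation invariance, or clustering at positive temperature is assumed. We compute $c$ for free fermions (Theorem \ref{thm:free}); the resulting separation of free-fermion phases overlaps with \cite{S1,S2}. We then show that an invertible state with $c\neq0$ has no commuting parent Hamiltonian with local topological order, and is not the unique ground state of any periodic commuting projector Hamiltonian (Theorem \ref{thm:nogo}).

\medskip

Tails are allowed throughout, and our automorphisms need not be generated by Hamiltonians. In particular a $p+ip$ superconductor or a Chern insulator cannot be disentangled by any almost local automorphism. This is a form of the expectation that chiral phases cannot be fully many-body localized \cite{NP}. It does not follow from the classification of strictly local automorphisms of the plane \cite{FH,KLH}, whose analogue with tails is, to our knowledge, available only in one dimension \cite{RWW}.

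\medskip

The difficulty is that we have no useful bound on the correlation length of a cold edge. We avoid it with an elementary fact: the interaction across a cut of a chain is a bounded perturbation, however large the systems on its two sides are. Moon's proof that the split property is stable \cite{M} also uses a cut, to compare two dynamics. Here we use one to compare two free energies, and obtain a bound on the energy current in a wire which needs no decay of correlations. The edge of a state stacked with its inverse can be turned into such a wire. Hence the two edge currents cancel, and neither can depend on how the edge was made.

\subsection{Notations and assumptions}

We work on $\zz^2$ with the supremum distance. Write $B_r(x)$ for the closed ball and $X^{+r}$ for the $r$-neighborhood of $X$. Each onsite algebra $\A_x$ is the tensor product of a matrix algebra and the CAR algebra of finitely many modes, with dimension bounded uniformly in $x$. The algebras $\A_X$ and $\A=\A_{\zz^2}$ are graded tensor products. All states, automorphisms and terms of Hamiltonians are even. For spin systems the grading can be ignored.

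Let $\tr$ be the tracial state and $\E_X$ the trace-preserving conditional expectation onto $\A_X$. The Gibbs state of $K=K^*\in\A$ is
\begin{equation}
\rho_K(a)=\tr(e^{-K}a)/\tr(e^{-K}).
\end{equation}
The standard facts about Gibbs states which we use are listed in the Appendix.

\medskip

The letter $g$ denotes a non-increasing function with $g(r)=O(r^{-n})$ for every $n$. Like the constant $C$, it may change from line to line. A bounded family $(a_x)$ in $\A$ is \textit{almost local} if $\norm{a_x-\E_{B_r(x)}a_x}\leq g(r)$ for all $x$. An automorphism $\alpha$ is \textit{almost local} if the graded commutator obeys
\begin{equation}
\norm{[\alpha(a),b]}\leq g(|x-y|)\norm a\norm b
\end{equation}
for homogeneous $a\in\A_x$, $b\in\A_y$. In that case
\begin{equation}\label{eq:local}
\norm{\alpha^{\pm1}(a)-\E_{X^{+r}}\alpha^{\pm1}(a)}\leq |X|g(r)\norm a,\qquad a\in\A_X .
\end{equation}
Indeed, tracing out a site is an average of signed conjugations by homogeneous unitaries $v$ of that site. So $\norm{z-\E_Yz}\leq\sum_{y\notin Y}\sup_{v\in\A_y}\norm{[z,v]}$ for homogeneous $z$. Apply this first to $\alpha^{-1}(b)$ with $Y=X^c$, and then to $\alpha(a)$ with $Y=X^{+r}$.

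Almost local automorphisms are closed under inverses, compositions and tensor products. They include all quantum cellular automata and, by Lieb-Robinson bounds, the dynamics of rapidly decaying interactions, such as the spectral flow along a gapped path \cite{NSY}.

\begin{definition}\label{def:inv}
A state $\omega$ of $\A$ is \textbf{invertible} if there are a state $\omega'$ of a second system $\A'$ and an almost local automorphism $\alpha$ of $\B=\A\otimes\A'$ such that $\varphi=(\omega\otimes\omega')\circ\alpha$ is a pure product state. We call $\omega'$ an inverse of $\omega$.
\end{definition}

This notion is due to Kitaev. Usually $\alpha$ is required to be generated by an interaction \cite{KSo}, so our class contains the usual one.

\medskip

Asymptotic statements refer to an integer parameter $w\to\infty$. A quantity is \textit{negligible}, written $\negl$, if it is $O(w^{-n})$ for every $n$, uniformly in the sites and regions involved. We write $a\approx b$ if $a-b$ has negligible norm. Sums of polynomially many negligible terms are negligible.

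\section{Edge currents}

\subsection{Reservoir-independent bounds on the energy current}

The following is a quantitative version of the statement of \cite{KS1} that a wire in equilibrium carries no energy current. The operator $M$ represents an arbitrary system attached to the two ends of the wire.

\begin{lemma}\label{lem:wire}
Let $N\geq6$, and let $M,b_1,\dots,b_N$ be Hermitian matrices such that
\begin{equation}
\norm{b_j}\leq b,\qquad \norm{[b_l,b_j]}\leq\eta\ \text{ for }|l-j|\geq2,\qquad \norm{[M,b_j]}\leq\eta\ \text{ for }1<j<N.
\end{equation}
Then the Gibbs state $\rho$ of $K=M+\sum_jb_j$ satisfies, for $1\leq j<N$,
\begin{equation}
|\rho([b_j,b_{j+1}])|\leq C\big(b^2N^{-1/2}+N^2\eta\big).
\end{equation}
The constant $C$ is universal. In particular, it does not depend on $\norm M$ or on the dimension.
\end{lemma}

\begin{proof}
Put $I_j=i[b_j,b_{j+1}]$ and $I=\sum_{j=2}^{N-2}I_j$. Since $\rho([K,b_j])=0$, we have $|\rho(I_j-I_{j-1})|\leq N\eta$ for $1<j<N$. So it suffices to show that $|\rho(I)|\leq C(b^2N^{1/2}+N^3\eta)$.

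Cut the wire at both ends and perturb it by the current. For $|\lambda|\leq1/b$, let
\begin{equation}
K_\lambda=K-b_1-b_N+\lambda I=M+\sum_{j=2}^{N-1}a_j ,
\end{equation}
where $a_j=b_j+\lambda I_j$ for $j\leq N-2$ and $a_{N-1}=b_{N-1}$. With $G=\sum_j ja_j$,
\begin{equation}
i[K_\lambda,G]=i[M,G]+\sum_{l<j}(j-l)\,i[a_l,a_j]=I+O(N|\lambda|b^3+N^3\eta).
\end{equation}
Here we used that $i[a_l,a_j]$ is $I_l+O(|\lambda|b^3)$ for $j=l+1$, is $O(|\lambda|b^3+\eta)$ for $j=l+2$, and is $O(\eta)$ for $j\geq l+3$.

The left-hand side has expectation zero in the Gibbs state of $K_\lambda$. The expectation of $I$ in that state is $-\frac{d}{d\lambda}\log\Tr\, e^{-K_\lambda}$. Integrating,
\begin{equation}
|\log\Tr\, e^{-K_\lambda}-\log\Tr\, e^{-K_0}|\leq C(N\lambda^2b^3+|\lambda|N^3\eta).
\end{equation}
Restoring $b_1+b_N$ changes each logarithm by at most $2b$. By the Peierls-Bogoliubov inequality,
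\begin{equation}
-\lambda\rho(I)\leq\log\Tr\, e^{-K-\lambda I}-\log\Tr\, e^{-K}\leq4b+C(N\lambda^2b^3+|\lambda|N^3\eta).
\end{equation}
Now take $\lambda=\pm b^{-1}N^{-1/2}$.
\end{proof}

\subsection{Thermal edges and commuting Hamiltonians}

Set $L=w^{15}$, $\Lambda=[0,L]^2$ and $\Lambda_d=[d,L-d]^2$. The exponent only serves to make the edge much longer than it is wide. We absorb the inverse temperature into the Hamiltonian.

\begin{definition}\label{def:edge}
A \textbf{thermal edge} for a state $\omega$ is a sequence of Hamiltonians $K=\sum_{x\in\Lambda}k_x$, indexed by $w$, with self-adjoint terms such that:
\begin{itemize}
\item[(i)] $\norm{k_x}\leq Cw$ and $k_x\approx\E_{B_w(x)}k_x$;
\item[(ii)] $\omega(k_x^2)\approx0$ for $x\in\Lambda_{2w}$;
\item[(iii)] the restrictions of $\rho_K$ and $\omega$ to $\A_{\Lambda_w}$ differ negligibly in norm.
\end{itemize}
\end{definition}

Condition (ii) is Kitaev's normalization, in which the ground state carries no bulk currents \cite{K}. Condition (iii) says that the bulk is cold. The current between two sites, and the current through a vertical cut of the lower edge, are
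\begin{equation}
j_{xy}=i\rho_K([k_x,k_y]),\qquad J(s,t)=\sum_{\substack{x_1\leq s<y_1\\ x_2,\,y_2<t}}j_{xy}.
\end{equation}
Put $\ell=\lfloor L/2\rfloor$ and $J_w(K)=J(\ell,\ell)$. By \eqref{eq:cont}, replacing $k_x$ with $\E_{B_w(x)}k_x$ changes all of these negligibly. We make this replacement whenever convenient.

The position of the cut is immaterial:
\begin{equation}\label{eq:cut}
J(s,t)\approx J_w(K)\qquad\text{for }5w\leq s,t\leq L-5w.
\end{equation}
To see this, note that $j_{xy}=0$ for $|x-y|>2w$. Also $j_{xy}\approx0$ if $x$ or $y$ lies in $\Lambda_{2w}$, by (ii), (iii) and the Cauchy-Schwarz inequality. This gives independence of $t$. Independence of $s$ follows by summing the conservation law $\sum_yj_{xy}=0$ over $s<x_1\leq s'$, $x_2<t$.

\begin{definition}\label{def:parent}
A \textbf{commuting parent} for $\omega$ is an almost local family of mutually commuting operators $0\leq q_x\leq1$ with $\omega(q_x)=0$ and the following property. There is $\kappa$ such that for all states $\sigma$, all $x$ and all $r\geq2$,
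\begin{equation}\label{eq:ltqo}
\norm{(\sigma-\omega)|_{\A_{B_r(x)}}}^2\leq r^\kappa\sum_{y\in B_{2r}(x)}\sigma(q_y)+g(r).
\end{equation}
\end{definition}

Inequality \eqref{eq:ltqo} is a version of local topological order \cite{BHM}. The $q_x$ need not be projections.

\begin{proposition}\label{prop:cancel}
Let $K$ and $K'$ be thermal edges for $\omega$ and $\omega'$. If $\Omega=\omega\otimes\omega'$ has a commuting parent, then
\begin{equation}
|J_w(K)+J_{w'}(K')|\leq C/w\qquad\text{for }w\leq w'\leq2w.
\end{equation}
\end{proposition}

\begin{proof}
Stack $K$ at scale $w$ with $K'$ at scale $w'$. Call the sum $H=\sum_xk_x$, where $k_x$ now denotes the sum of the two terms at $x$, and let $\rho=\rho_H$. The currents of the two layers add. Put $u=2w$, so that $k_x$ is supported in $B_u(x)$, and define nested strips along the lower edge:
\begin{equation}
S_n=[(1+n)u,\ \ell-nu]\times[(1+n)u,\ (18-n)u],\qquad 0\leq n\leq5.
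\end{equation}
Then $\rho\approx\Omega$ on $S_0$, and $\rho(k_x^2)\approx\Omega(k_x^2)\approx0$ for $x\in S_1$.

Replace each term $q_y$ of the parent by $\E_{B_u(y)}q_y$. The new terms are positive and have negligible commutators. The operator $Q=\sum_{y\in S_3}q_y$ is supported in $S_2$, and $\rho(Q)\approx0$. From here on we work in the matrix algebra of a finite region containing all supports.

\medskip

\textit{Step 1: averaging.} Let $m$ be a large constant, chosen at the end, and put
\begin{equation}
\Theta(a)=w^{-2m}\int_0^{w^{2m}}e^{itQ}ae^{-itQ}\,dt,\qquad\tilde k_x=\Theta(k_x).
\end{equation}
We claim that
\begin{equation}\label{eq:dressed}
\norm{[Q,\tilde k_x]}\leq Cw^{1-2m},\qquad\tilde k_x\approx\E_{B_{3u}(x)}\tilde k_x,\qquad\rho\big((\tilde k_x-k_x)^2\big)\approx0.
\end{equation}
The first bound follows by integrating a derivative. For the second, write $Q=Q_1+Q_2$, where $Q_1$ collects the terms with $|y-x|\leq2u$. Then $[Q_2,k_x]=0$ and $[Q_1,Q_2]\approx0$. So for polynomially long times the evolution of $k_x$ by $Q$ agrees with that by $Q_1$, up to a negligible error.

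For the third, note that $\tilde k_x=k_x$ if $x\notin S_1$. If $x\in S_1$, then in the seminorm $\norm a_\rho=\rho(a^*a)^{1/2}$ both $k_x$ and $\tilde k_x$ are negligible, because
\begin{equation}
\norm{e^{itQ}k_xe^{-itQ}}_\rho\leq\norm{k_x}_\rho+|t|\,\norm{k_x}\,\norm Q_\rho .
\end{equation}

\medskip

\textit{Step 2: detaching the edge from the bulk.} Let $H_5=\sum_{x\in S_5}k_x$, and let $\tilde\rho$ be the Gibbs state of
\begin{equation}
\tilde H=w^mQ+\Theta(H-H_5).
\end{equation}
We show that $\tilde\rho$ is close to $\rho$, using the free energy $F$ of the Appendix. By \eqref{eq:dressed} we have $\rho(\tilde H)\approx\rho(H)$, so $F_{\tilde H}(\rho)\approx F_H(\rho)$. The state $\sigma=\tilde\rho\circ\Theta$ satisfies $\sigma(Q)=\tilde\rho(Q)$, and $S(\sigma)\geq S(\tilde\rho)$ by concavity. Hence
\begin{equation}
F_{\tilde H}(\tilde\rho)\geq w^m\sigma(Q)-\sigma(H_5)+F_H(\sigma)\geq w^m\sigma(Q)-\sigma(H_5)+F_H(\rho).
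\end{equation}
For $x\in S_5$ we have $B_{2u}(x)\subset S_3$ and $\Omega(k_x)\approx0$. So \eqref{eq:ltqo} gives $|\sigma(H_5)|\leq w^{m_0}\sigma(Q)^{1/2}+\negl$, with $m_0$ independent of $m$. Therefore
\begin{equation}
F_{\tilde H}(\rho)-F_{\tilde H}(\tilde\rho)\leq w^{m_0}\sigma(Q)^{1/2}-w^m\sigma(Q)+\negl\leq\tfrac14w^{2m_0-m}+\negl .
\end{equation}
By \eqref{eq:var}, for large $w$,
\begin{equation}\label{eq:close}
\norm{\rho-\tilde\rho}\leq w^{m_0-m/2}.
\end{equation}

\medskip

\textit{Step 3: the wire.} Let $N$ be maximal with $6u(N+1)\leq\ell-5u$, so that $N$ is of order $w^{14}$. For $1\leq j\leq N$ put
\begin{equation}
W_j=\{x:\ 6uj<x_1\leq6u(j+1),\ 0\leq x_2<6u\},\qquad b_j=\sum_{x\in W_j}\tilde k_x,
\end{equation}
and let $M=\tilde H-\sum_jb_j$. Non-adjacent blocks are more than $6u$ apart. Since the terms in $S_5$ have been removed, every $\tilde k_x$ occurring in $M$ has $x$ at distance more than $6u$ from $W_2,\dots,W_{N-1}$. By \eqref{eq:dressed}, Lemma \ref{lem:wire} applies with $b=Cw^3$ and $\eta=Cw^{3-m}$. Together with \eqref{eq:close} it gives
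\begin{equation}
|\rho([b_1,b_2])|\leq C\big(w^{-1}+w^{31-m}+w^{6+m_0-m/2}\big).
\end{equation}
Fix $m$ so large that this is $O(1/w)$. By \eqref{eq:dressed} and the Cauchy-Schwarz inequality we may replace $\tilde k_x$ by $k_x$ on the left. Then $i\rho([b_1,b_2])$ becomes the sum of the currents $J(12u,6u)$ of the two layers, and \eqref{eq:cut} finishes the proof.
\end{proof}

\subsection{Automorphic equivalence and the chiral central charge}

Let $\omega$ be invertible, with $\omega',\alpha,\varphi$ as in Definition \ref{def:inv}, and let $\Omega=\omega\otimes\omega'$. For finite $X$, let $\Pi_X\in\B_X$ be the rank one projection defining $\varphi$ on $X$. Put
\begin{equation}
q_x=\alpha(1-\Pi_{\{x\}})\in\B,\qquad h_x=(\id\otimes\omega')(q_x)\in\A .
\end{equation}
Both families are almost local and lie between $0$ and $1$, and $\Omega(q_x)=\omega(h_x)=0$. The $q_x$ commute, and $\alpha(1-\Pi_X)\leq\sum_{x\in X}q_x$. The $h_x$ need not commute.

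\begin{lemma}\label{lem:tests}
\begin{itemize}
\item[(a)] If $(a_x)$ is an almost local family of even elements of $\B$ with $0\leq a_x\leq1$ and $\Omega(a_x)=0$, then $a_x\leq\sum_{y\in B_r(x)}q_y+g(r)$. If the $a_x$ lie in $\A$, the same holds with $h_y$ in place of $q_y$.
\item[(b)] For every state $\sigma$ of $\B$ and every finite $X$,
\begin{equation}\label{eq:fid}
\norm{(\sigma-\Omega)|_{\B_X}}\leq2\,\sigma\big(\alpha(1-\Pi_{X^{+r}})\big)^{1/2}+|X|g(r).
\end{equation}
In particular $(q_x)$ is a commuting parent for $\Omega$.
\item[(c)] If states $\rho$ of $\A$ satisfy $\rho(h_x)\approx0$ for $x\in\Lambda_{w/2}$, then $\rho\approx\omega$ on $\A_{\Lambda_w}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $z=\E_{B_r(x)}\alpha^{-1}(a_x)$ and $\Pi=\Pi_{B_r(x)}$. Then $0\leq z\leq1$ and $\norm{z\Pi}^2\leq\varphi(z)\leq g(r)$. So $\alpha^{-1}(a_x)$ is within $g(r)$ of $(1-\Pi)z(1-\Pi)\leq1-\Pi$. Apply $\alpha$, and for the second claim also $\id\otimes\omega'$.

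(b) On $\B_Y$ the state $\varphi$ is pure, so any state $\sigma'$ is within $2\sigma'(1-\Pi_Y)^{1/2}$ of it. Take $\sigma'=\sigma\circ\alpha$ and $Y=X^{+r}$, and use \eqref{eq:local}.

(c) Apply (b) to $\rho\otimes\omega'$ with $X=\Lambda_w$ and $r=w/2$.
\end{proof}

\begin{proposition}\label{prop:exist}
The Hamiltonians $K=w\sum_{x\in\Lambda}h_x$ form a thermal edge for $\omega$.
\end{proposition}

\begin{proof}
Conditions (i) and (ii) are clear. Truncate the terms so that $K\in\A_{\Lambda^{+w}}$. Let $\rho=\rho_K$, $\mu(X)=\sum_{x\in X}\rho(h_x)$ and $r=\lfloor w^{1/4}\rfloor$. By Lemma \ref{lem:tests}(c) we must show that $\mu(\Lambda_{w/2})\approx0$. Fix a square $X$ with $X^{+2r}\subset\Lambda$. We will move the excitations in $X$ to an auxiliary system and compare free energies.

\medskip

Consider the algebra and the state
\begin{equation}
\A\otimes(\A_1\otimes\A_1')\otimes(\A_2\otimes\A_2'),\qquad\sigma=\rho\otimes\Omega\otimes\Omega ,
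\end{equation}
where the subscripts label copies. This algebra contains three copies of $\B$, namely $\B^0=\A\otimes\A_1'$, $\B^1=\A_1\otimes\A_1'$ and $\B^2=\A_2\otimes\A_2'$. Write $q_x^0,q_x^1,q_x^2$ for the corresponding copies of $q_x$.

Let $U\in\B^0\otimes\B^2$ be the image under $\alpha\otimes\alpha$ of the graded swap of the sites in $X$; such conjugated swaps go back to \cite{ANW}. Conjugation by $U$ is almost local uniformly in $X$, and it preserves $\omega\otimes\Omega\otimes\Omega$. It changes a member $a_x$ of an almost local family negligibly if $x\notin X^{+r}$. Put $\sigma'=\sigma(U^*\,\cdot\,U)$.

\medskip

We have $\sigma'(q_y^0)=0$ for $y\in X$, and $\sigma'(q_y^0)=\rho(h_y)$ otherwise. Apply the first inequality of Lemma \ref{lem:tests}(a) to $h_x\in\B^0$ for $x\in X^{+r}$. Since $|B_r(x)|\leq9r^2$,
\begin{equation}\label{eq:gain}
\sigma'(K)-\sigma(K)\leq-w\mu(X)+9wr^2\mu(X^{+2r}\setminus X)+\negl .
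\end{equation}

Next let $\mathcal N=\sum_{x\in\Lambda^{+w}}(q_x^1+q_x^2)$. Its terms with $x\notin X^{+r}$ are negligible in $\sigma'$. For the others, $\sigma'(q_x^n)=\rho(a_x)$, where $a_x=(\id\otimes\Omega\otimes\Omega)(U^*q_x^nU)\in\A$ and $n=1,2$. These families are almost local uniformly in $X$, and $\omega(a_x)=0$. The second inequality of Lemma \ref{lem:tests}(a) gives
\begin{equation}\label{eq:cost}
\sigma'(\mathcal N)\leq18r^2\mu(X^{+2r})+\negl .
\end{equation}

Now restrict to the matrix algebra generated by $\A_{\Lambda^{+w}}$ and the copies of $\alpha(\B_{\Lambda^{+w}})$ in $\B^1$ and $\B^2$. It contains $K$, $\mathcal N$, and an even unitary at negligible distance from $U$. On the two auxiliary factors $\sigma$ is pure, and $\sigma(\mathcal N)=0$. So $F_{K+r\mathcal N}(\sigma)$ exceeds the minimum of $F_{K+r\mathcal N}$ by
\begin{equation}
\log\Tr\, e^{-r\mathcal N}\leq C|\Lambda^{+w}|e^{-r}\approx0,
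\end{equation}
where the trace is over the auxiliary factors. Unitaries preserve entropy, so
\begin{equation}\label{eq:passive}
\sigma'(K)+r\sigma'(\mathcal N)\geq\sigma(K)-\negl .
\end{equation}

\medskip

For large $w$ we have $18r^3\leq w/2$. Then \eqref{eq:gain}, \eqref{eq:cost} and \eqref{eq:passive} give $\mu(X)\leq19r^2\mu(X^{+2r}\setminus X)+\negl$. As in the hole-filling method for elliptic equations, add $19r^2\mu(X)$ to both sides to obtain
\begin{equation}
\mu(X)\leq\Big(1-\frac1{20r^2}\Big)\mu(X^{+2r})+\negl .
\end{equation}
Iterate this $\lfloor w/(4r)\rfloor$ times, starting from $X=\Lambda_{w/2}$. Since $\mu(\Lambda)\leq|\Lambda|$, we find $\mu(\Lambda_{w/2})\leq|\Lambda|e^{-w^{1/4}/C}+\negl$, which is negligible.
\end{proof}

\begin{theorem}\label{thm:main}
For every invertible state $\omega$ there is a unique real number $c(\omega)$ such that every thermal edge $K$ for $\omega$ satisfies
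\begin{equation}
J_w(K)=\frac{\pi}{12}\,c(\omega)+O(1/w).
\end{equation}
It has the following properties.
\begin{itemize}
\item[(a)] $c(\omega\circ\theta)=c(\omega)$ for every almost local automorphism $\theta$.
\item[(b)] $c(\omega_1\otimes\omega_2)=c(\omega_1)+c(\omega_2)$.
\item[(c)] $c(\omega)=0$ if $\omega$ has a commuting parent, and in particular if $\omega$ is a product state.
\item[(d)] $c$ changes sign under time reversal, that is, under an onsite antilinear $*$-automorphism.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\omega'$ be an inverse of $\omega$. It is itself invertible, so by Proposition \ref{prop:exist} both states have thermal edges. Let $K$ and $K'$ be any such edges. By Lemma \ref{lem:tests}(b), Proposition \ref{prop:cancel} applies, with the two states in either order. For $w\leq w'\leq2w$,
\begin{equation}
|J_{w'}(K)-J_w(K)|\leq|J_{w'}(K)+J_w(K')|+|J_w(K')+J_w(K)|\leq C/w .
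\end{equation}
Summing over dyadic scales shows that $J_w(K)$ converges, with error $O(1/w)$. Its limit equals $-\lim_wJ_w(K')$, which does not depend on $K$. This defines $c(\omega)$ and shows that $c(\omega)=-c(\omega')$ for every inverse $\omega'$.

The state $\omega'$ is also an inverse of $\omega\circ\theta$, by means of $(\theta^{-1}\otimes\id)\circ\alpha$. This proves (a). The sum of thermal edges for $\omega_1$ and $\omega_2$ is a thermal edge for $\omega_1\otimes\omega_2$, which proves (b). For (c), apply Proposition \ref{prop:cancel} with a second layer whose onsite algebras are $\cc$. For (d), applying the antilinear automorphism to the terms of $K$ gives a thermal edge for the reversed state, in which every $j_{xy}$ has changed sign.
\end{proof}

For the edge of Proposition \ref{prop:exist}, the theorem says that the Hamiltonian $\sum_{x\in\Lambda}h_x$ at temperature $T=1/w$ carries the edge energy current $\frac\pi{12}c(\omega)T^2+O(T^3)$.

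\subsection{Comment on anyons and quantization}

Proposition \ref{prop:cancel} does not use invertibility. It shows, for example, that $J_w(K)\to0$ for any thermal edge of any state with a commuting parent, whether or not it has anyons. More generally, the proof of Theorem \ref{thm:main} defines $c(\omega)$ whenever $\omega$ and some $\omega'$ have thermal edges and $\omega\otimes\omega'$ has a commuting parent. We have proved the existence of thermal edges only for invertible states. We also do not prove that $c$ is quantized.

\section{Application to chiral phases}

\subsection{Free fermions}

Let $\hh=\ell^2(\zz^2)\otimes\cc^{2d}$, with its standard basis $e_{x,a}$ and complex conjugation. The CAR algebra is generated by operators $\gamma(v)$, linear in $v\in\hh$, with $\gamma(v)^*=\gamma(\bar v)$ and $\{\gamma(v)^*,\gamma(v')\}=\langle v,v'\rangle$. Let $P$ be an orthogonal projection with
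\begin{equation}
P+\bar P=1,\qquad\norm{P_{xy}}\leq g(|x-y|).
\end{equation}
The Fock state $\omega_P$ is determined by $\omega_P(\gamma(v)\gamma(v)^*)=0$ for $v\in P\hh$. Ground states of gapped, finite-range quadratic Hamiltonians have this form, with or without disorder. The Chern number $\nu(P)$ is recalled in the Appendix. It is $\pm1$ for the $p\pm ip$ superconductor.

\begin{theorem}\label{thm:free}
The state $\omega_P$ is invertible, and $c(\omega_P)=\nu(P)/2$.
\end{theorem}

\begin{proof}
\textit{Step 1: an inverse.} This step is standard. The operator $\mathsf J=i(2P-1)$ is real and orthogonal, with square $-1$. On $\hh\oplus\hh$, the operators $\mathsf J_1=\mathsf J\oplus(-\mathsf J)$ and $\mathsf J_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ anticommute. So $O=(\mathsf J_0+\mathsf J_1)/\sqrt2$ is real orthogonal, has rapidly decaying entries, and satisfies $O\mathsf J_0=\mathsf J_1O$. The automorphism $\alpha(\gamma(v))=\gamma(Ov)$ is almost local. The state $(\omega_P\otimes\omega_{\bar P})\circ\alpha$ is the Fock state of the onsite projection $(1-i\mathsf J_0)/2$, which is a product state.

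Bounding $1-\Pi_{\{x\}}$ by the onsite number operator gives
\begin{equation}\label{eq:hfree}
h_x\leq\sum_{a=1}^{2d}\gamma(v_{x,a})\gamma(v_{x,a})^*,
\end{equation}
where the vectors $v_{x,a}\in P\hh$ decay rapidly away from $x$.

\medskip

\textit{Step 2: a thermal edge.} Let $\psi$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/4,\infty)$. Put $\beta=w^{1/4}$ and
\begin{equation}
f(x)=\beta\prod_{n=1,2}\psi\Big(\frac{x_n}w\Big)\psi\Big(\frac{L-x_n}w\Big),\qquad k_x=f(x)\sum_a\gamma(Pe_{x,a})\gamma(Pe_{x,a})^* .
\end{equation}
Conditions (i) and (ii) of Definition \ref{def:edge} hold. Write $T_f=PfP$. Then $K$ is the second quantization of the finite rank operator $T_f$ on $P\hh$. So, with $\nF(\lambda)=(1+e^\lambda)^{-1}$,
\begin{equation}
\rho_K(\gamma(v)\gamma(v')^*)=\langle v',\nF(T_f)v\rangle,\qquad v,v'\in P\hh .
\end{equation}
Since $|\nF'|\leq1$, the spectral theorem gives, for $v\in P\hh$ and real $\lambda$,
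\begin{equation}\label{eq:fermi}
\norm{(\nF(T_f)-\nF(\lambda))v}\leq\norm{(T_f-\lambda)v}\leq\norm{(f-\lambda)v}.
\end{equation}
Now $f=\beta$ on $\Lambda_{w/4}$ and $\nF(\beta)\approx0$. Hence $\nF(T_f)v\approx0$ whenever $v\in P\hh$ decays rapidly away from a point of $\Lambda_{w/2}$. By \eqref{eq:hfree} and Lemma \ref{lem:tests}(c), condition (iii) holds.

\medskip

\textit{Step 3: the current.} Let $\chi(x_1)=\psi((x_1-\ell)/w)$. Define $f_-=(1-\chi)f$ and $f_+=\chi f$ for $x_2<\ell$, and $f_\pm=0$ for $x_2\geq\ell$. By \eqref{eq:cut} and the antisymmetry of $j_{xy}$,
\begin{equation}\label{eq:trace}
\begin{split}
J_w(K)&\approx\sum_s\big(\chi(s+1)-\chi(s)\big)J(s,\ell)=\sum_{x_2,\,y_2<\ell}(1-\chi(x_1))\chi(y_1)\,j_{xy}\\
&=i\,\Tr\big(\nF(T_f)[T_{f_-},T_{f_+}]\big)=i\sum_{x,a}\big\langle\nF(T_f)Pe_{x,a},\,\mathsf C(f_-,f_+)e_{x,a}\big\rangle .
\end{split}
\end{equation}
Here $\mathsf C(\xi,\zeta)=P[[\xi,P],[\zeta,P]]P$, which equals $[T_\xi,T_\zeta]$ for bounded functions $\xi,\zeta$.

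Only the box $\mathcal D=[\ell-w,\ell+w]\times[-w,w]$ contributes more than a negligible amount to the last sum. Indeed, $\mathsf C(f_-,f_+)e_{x,a}$ decays rapidly in the distance of $x$ from the support of either function. This removes all $x$ outside $[\ell-w,\ell+w]\times[-w,\ell+w]$. For the remaining $x$ with $x_2>w$, we have $\nF(T_f)Pe_{x,a}\approx0$ by Step 2.

On $\mathcal D^{+w}$ we have $f(x)=f_0(x_2)$, where $f_0(x_2)=\beta\psi(x_2/w)$. There the first and second derivatives of $f_\pm$ are $O(\beta/w)$ and $O(\beta/w^2)$. The entries of $[f_\pm,P]$ are $(f_\pm(y)-f_\pm(z))P_{yz}$. Expand them around $x\in\mathcal D$ and use the rapid decay of $P$. With $X_1,X_2$ the position operators, this gives
\begin{equation}\label{eq:expand}
\mathsf C(f_-,f_+)e_{x,a}=(\partial_1f_-\partial_2f_+-\partial_2f_-\partial_1f_+)(x)\,\mathsf C(X_1,X_2)e_{x,a}+O(\beta^2w^{-3}).
\end{equation}
The Jacobian here equals $-\chi'f_0f_0'$, which is $O(\beta^2w^{-2})$. By \eqref{eq:fermi}, $\nF(T_f)Pe_{x,a}=\nF(f_0(x_2))Pe_{x,a}+O(\beta/w)$. Put $G(\lambda)=\int_0^\lambda s\,\nF(s)\,ds$. Since $|\mathcal D|=O(w^2)$, equation \eqref{eq:trace} becomes
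\begin{equation}\label{eq:marker}
J_w(K)=-i\sum_{x\in\mathcal D}\sum_a\chi'(x_1)\,(G\circ f_0)'(x_2)\,\langle e_{x,a},\mathsf C(X_1,X_2)e_{x,a}\rangle+O(\beta^3/w).
\end{equation}

Finally, apply the expansion \eqref{eq:expand} to the pair $\chi$, $G\circ f_0$. The first is constant away from $\ell\leq x_1\leq\ell+w/4$. The second is constant away from $0\leq x_2\leq w/4$, with first and second derivatives $O(\beta/w)$ and $O(\beta^2/w^2)$. So the double sum in \eqref{eq:marker} equals $\Tr\,\mathsf C(\chi,G\circ f_0)+O(\beta^2/w)$. Both $\chi$ and $G\circ f_0/G(\beta)$ are switch functions, and $G(\infty)=\pi^2/12$. By \eqref{eq:chern},
\begin{equation}
J_w(K)=\frac{G(\beta)}{2\pi}\,\nu(P)+O(w^{-1/4})\longrightarrow\frac\pi{12}\cdot\frac{\nu(P)}2 .\qedhere
\end{equation}
\end{proof}

\subsection{Absence of commuting Hamiltonians}

Call a family $(p_x)$ \textit{periodic} if it is covariant under a finite index group of lattice translations.

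\begin{theorem}\label{thm:nogo}
Let $\omega$ be an invertible state with $c(\omega)\neq0$. For example, let $\omega=(\omega_P\otimes\varphi_0)\circ\theta$, where $\nu(P)\neq0$, $\varphi_0$ is a pure product state and $\theta$ is almost local. Then:
\begin{itemize}
\item[(a)] no almost local automorphism maps $\omega$ to a product state;
\item[(b)] $\omega$ has no commuting parent;
\item[(c)] there is no periodic, almost local family of commuting projections $p_x$ such that $\omega$ is the only state with $\omega(p_x)=0$ for all $x$.
\end{itemize}
\end{theorem}

\begin{proof}
The example has $c=\nu(P)/2$ by Theorems \ref{thm:main} and \ref{thm:free}. Statements (a) and (b) follow from Theorem \ref{thm:main}. Statement (c) follows from (b) and Lemma \ref{lem:unique} below.
\end{proof}

It remains to show that, for invertible states, uniqueness of the ground state implies the quantitative condition \eqref{eq:ltqo}.

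\begin{lemma}\label{lem:unique}
Let $\omega$ be invertible, and let $(p_x)$ be a periodic, almost local family of commuting projections. If $\omega$ is the only state which vanishes on all $p_x$, then $(p_x)$ is a commuting parent for $\omega$.
\end{lemma}

\begin{proof}
For positive integers $R$ and $D$ define
\begin{equation}
t_{x,R}=(\id\otimes\omega')\big(\alpha(1-\Pi_{B_R(x)})\big),\qquad Z_{x,R}=\prod_{y\in B_{4R+D}(x)}(1-p_y),
\end{equation}
and let $\varepsilon(R)=\sup_x\norm{Z_{x,R}\,t_{x,R}\,Z_{x,R}}$. We claim that there are $R_0$ and $g$, independent of $D$, such that
\begin{equation}\label{eq:boot}
R\geq R_0\ \text{ and }\ \varepsilon(R)\leq1/100\quad\Longrightarrow\quad\varepsilon(2R)\leq g(R).
\end{equation}

Fix $x$ and write $Z=Z_{x,2R}$, $t=t_{x,2R}$. The ball $B_{4R}(x)$ is covered by $16$ balls $B_R(y)$ with $|y-x|\leq3R$, and $Z\leq Z_{y,R}$ for each of them. So any state $\sigma$ with $\sigma(Z)=1$ has $\sigma(t_{x,4R})\leq16/100$. By \eqref{eq:fid}, applied to $\sigma\otimes\omega'$, for $R_0$ large enough
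\begin{equation}\label{eq:rough}
\norm{(\sigma-\omega)|_{\A_{B_{3R}(x)}}}\leq9/10 .
\end{equation}

Let $\bar t$ be obtained from $t$ by applying the commuting maps $a\mapsto p_yap_y+(1-p_y)a(1-p_y)$ for all $y\in B_{8R+D}(x)$. Then $\bar t\geq0$, $\omega(\bar t)=0$, and $\bar tZ=Z\bar t=ZtZ$. Moreover $\bar t$ is within $g(R)$ of a positive element of $\A_{B_{3R}(x)}$. Indeed, the maps with $|y-x|>5R/2$ together change $t$ by at most $g(R)$, and each of the other $p_y$ is within $g(R)$ of $\A_{B_{3R}(x)}$.

Suppose $\lambda=\norm{\bar tZ}>0$. Choose a state $\sigma$ with $\sigma(Z)=1$ and $\sigma(\bar t)=\lambda$. Its spectral measure for $\bar t$ is concentrated at $\lambda$. So $a=1-e^{-5\bar t/\lambda}$ satisfies $\sigma(a)>99/100$ and $\omega(a)=0$. It is also within $5g(R)/\lambda$ of a contraction in $\A_{B_{3R}(x)}$. By \eqref{eq:rough}, $99/100\leq9/10+10g(R)/\lambda$. This proves \eqref{eq:boot}.

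\medskip

Enlarge $R_0$ so that $g(R_0)\leq1/100$ in \eqref{eq:boot}. By weak-$*$ compactness and uniqueness, states with $\sigma(Z_{x,R_0})=1$ converge to $\omega$ on each fixed ball around $x$ as $D\to\infty$. By periodicity this is uniform in $x$. The family $(t_{x,R_0})$ is almost local and vanishes in $\omega$, so we can fix $D$ with $\varepsilon(R_0)\leq1/100$. By induction, $\varepsilon(R)\leq g(R/2)$ for $R=2^nR_0$, $n\geq1$. For these $R$,
\begin{equation}
h_x\leq t_{x,R}\leq2Z_{x,R}\,t_{x,R}\,Z_{x,R}+2(1-Z_{x,R})\leq2g(R/2)+2\sum_{y\in B_{4R+D}(x)}p_y .
\end{equation}
Given a large $r$, take the largest such $R$ with $4R+D\leq r/2$. Apply \eqref{eq:fid} to $\sigma\otimes\omega'$, with $X=B_r(x)$ and margin $r/2$, and insert the last bound. This gives \eqref{eq:ltqo}. Bounded values of $r$ are absorbed into $g$.
\end{proof}

\section{Appendix: Gibbs states and the Chern number}

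We state here the known results used above. On a matrix algebra, let $S$ be the von Neumann entropy and $F_K(\sigma)=\sigma(K)-S(\sigma)$. Then $F_K(\rho_K)=-\log\Tr\, e^{-K}$, and $F_K(\sigma)-F_K(\rho_K)$ is the relative entropy of $\sigma$ with respect to $\rho_K$. By Pinsker's inequality \cite{OP},
\begin{equation}\label{eq:var}
F_K(\sigma)-F_K(\rho_K)\geq\tfrac12\norm{\sigma-\rho_K}^2 .
\end{equation}
In particular, for Hermitian $V$,
\begin{equation}
-\rho_K(V)\leq\log\Tr\, e^{-K-V}-\log\Tr\, e^{-K}\leq\norm V ,
\end{equation}
where the lower bound is the Peierls-Bogoliubov inequality. Adding \eqref{eq:var} for the pairs $(K,\rho_{K'})$ and $(K',\rho_K)$ gives
\begin{equation}\label{eq:cont}
\norm{\rho_K-\rho_{K'}}\leq\norm{K-K'} .
\end{equation}
By continuity, \eqref{eq:cont} holds for all self-adjoint $K,K'\in\A$.

\medskip

A \textit{switch function} on $\zz$ is equal to $0$ near $-\infty$ and to $1$ near $+\infty$.

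\begin{lemma}[\cite{ASS,EGS}; Appendix C of \cite{K}]
Let $P$ be an orthogonal projection on $\hh$ with rapidly decaying entries, and let $\chi_1,\chi_2$ be switch functions of $x_1,x_2$ respectively. Then the operator below is trace class, and
\begin{equation}\label{eq:chern}
\nu(P)=-2\pi i\,\Tr\big(P[[\chi_1,P],[\chi_2,P]]P\big)
\end{equation}
is an integer which does not depend on $\chi_1,\chi_2$. For periodic $P$ it is the Chern number of the Bloch bundle, with the orientation fixed by the sign in \eqref{eq:chern}.
\end{lemma}

\end{document}
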